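# THE CROSSING NUMBER OF MUTANT KNOTS

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Few operations on a knot are as hard to detect as mutation. A *Conway sphere* for a knot $K$ is a 2-sphere in $S^3$ that meets $K$ transversely in four points. To *mutate* $K$, one cuts along such a sphere, turns one of the two tangles through angle $\pi$ about a coordinate axis, and reglues. This preserves the Jones polynomial, the double branched cover and the hyperbolic volume [14]. Its effect on the crossing number $c(K)$ is much harder to understand.

Call a Conway sphere *visible* in a diagram if it lies over a simple closed curve that crosses the diagram four times. Mutation along a visible sphere adds no crossings. But a given sphere need not be visible in a minimal diagram, and normal surface theory gives only exponential control over its position. For alternating knots, Menasco's work [11] shows that mutants are again alternating, so they have the same crossing number. For general knots, I know of no earlier linear bound, even for one mutation. We prove such a bound, with a constant that does not depend on the number of mutations.

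**Theorem 1.1.** *There is a universal constant $C$ such that, whenever a knot $K'$ is obtained from a knot $K$ by a finite sequence of mutations,*
$$c(K)/C\le c(K')\le C\,c(K).$$

We do not compute $C$, and the theorem does not decide whether the two crossing numbers are equal.

A Conway sphere $S$ is *essential* if $S-K$ is incompressible in $S^3-K$. The proof also shows that crossing number is additive along such spheres, up to a bounded factor.

**Theorem 1.2.** *There is a universal constant $C$ such that any essential Conway sphere for any prime knot $K$ is visible in some diagram of $K$ with at most $C\,c(K)$ crossings.*

The closest earlier results are Lackenby's. He proved the analogue of Theorem 1.2 for spheres meeting the knot twice, with constant $152$ [5], which Qiu and Wang have since improved [13]. He also bounded the crossing number of a companion by $10^{13}$ times that of its satellite [7]. Four punctures bring a new difficulty. The two tangles can be glued in infinitely many ways, so small diagrams for both do not give a small diagram for their union. The gluing map must be bounded as well.

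Our starting point is the idea behind Lackenby's theorem on core curves of solid tori [6]. A normal surface may be exponentially large, but all except linearly many of its normal discs are hidden by the *parallelity bundle*, the union of the product regions between adjacent discs of the same type. A curve that can be steered away from the hidden discs has linear complexity. In [6], Brouwer's theorem supplies such a curve.

Here is an outline of the proof. We put the characteristic Conway spheres of Bonahon and Siebenmann [1] into normal form. A curve that splits the punctures of one of these spheres into pairs cannot be hidden on both sides, because it would then lie on an essential annulus on each side. So we can find coordinates on every sphere that avoid the hidden discs. Following [5], we move some strands to the edge of the parallelity bundle and draw each complementary piece separately. The total number of crossings is linear, and so is the total size of the gluing maps, which we measure in the Farey tree as in [8]. Every other essential Conway sphere lies in a piece of Montesinos type. Known results let us redraw these pieces in a standard form. The outcome is a number that is comparable to $c(K)$ and is exactly invariant under mutation.

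We write $a\lesssim b$ if $a\le Cb$ for a universal constant $C$. Likewise, "bounded" means bounded by a universal constant.

## 2. Conway spheres and rings

Until the proof of Theorem 1.1 at the end of the paper, $K$ is a non-trivial prime knot. Surfaces are transverse to $K$, and isotopies of surfaces preserve $K$.

Let $S$ be a Conway sphere, and call the points of $S\cap K$ *punctures*. A simple closed curve in $S-K$ is *small* if it bounds a disc in $S$ containing at most one puncture. It is *peripheral* if this disc contains a puncture, or equivalently if the curve has odd linking number with $K$. The isotopy class of a curve that is not small is a *slope*.

A *frame* is a set of three slopes with pairwise intersection number two. Frames are the vertices of the Farey tree, where two frames are adjacent if they share two slopes. Write $d$ for distance in this tree. We use the following standard facts.

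1. Identify the slopes with $\mathbb Q\cup\{\infty\}$. A frame whose slopes $p/q$ all satisfy $|p|,|q|\le N$ is within distance $2N$ of $\{\infty,0,1\}$.
2. For rational $s\in(0,1)$, let $\|s\|$ be the sum of its partial quotients. The nearest frame to $\{\infty,0,1\}$ that contains $s$ is at distance $\|s\|-1$.
3. The mapping class group of $S-K$ acts on the tree with finite stabilisers and finite quotient. The three mutations fix every slope.

Let $F$ be a union of disjoint essential Conway spheres. The closure $P$ of a component of $S^3-F$ is a *piece*, and the components of $P\cap K$ are its *strands*.

**Lemma 2.1.** *A sphere in a piece $P$ that meets $K$ twice bounds a ball in $P$ that meets $K$ in an unknotted arc.*

*Proof.* Push the sphere into the interior of $P$. As $K$ is prime, it bounds such a ball in $S^3$. The complement of the arc in this ball has cyclic fundamental group, so the ball contains no component of $F$. $\square$

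A piece is the complement of some open balls. A *diagram* of it is like a knot diagram, except that each ball is represented by a disc, or *hole*, on whose boundary four strands end. A diagram gives each component of $\partial P$ the frame $\{\infty,0,1\}$ in the usual tangle coordinates. If every piece has a diagram, each sphere $S$ of $F$ gets two frames. Let $d(S)$ be the distance between them.

**Lemma 2.2.** *If the diagrams of the pieces have $x$ crossings in total, then $K$ has a diagram with $\lesssim x+\sum_S(1+d(S))$ crossings in which every sphere of $F$ is visible.*

*Proof.* By fact (3), the gluing map along $S$ is a product of $\lesssim 1+d(S)$ standard half twists. Insert the diagrams into one another's holes, placing the corresponding four-strand braid in a collar of each hole. $\square$

We now describe the pieces of Montesinos type. Let $J$ be a knot, possibly trivial, with regular neighbourhood $V$. Run two parallel strands around $V$ with linking number zero, and insert $e\in\mathbb Z$ half twists. Remove $k$ balls, called *slots*, placed in a row so that both strands enter each slot on the left and leave on the right. In each slot, $\infty$ is the slope of a meridian of $V$. Fill some of the slots with rational tangles of slopes $s_i\in(0,1)$. When $J$ is trivial, we require that $k\ge3$.

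A piece of this form is a *ring*, and such a description is a *presentation* of it. If $J_1,J_2,\dots$ are the prime summands of $J$, the *weight* of the presentation is
$$w=k+|e|+\sum_i\|s_i\|+\sum_i c(J_i).$$
A presentation gives a diagram with $\lesssim w$ crossings, and a frame containing $\infty$ on each empty slot. Flypes transfer half twists between the slots and $e$. So any choice of frames containing $\infty$ is realised by some presentation.

A Conway sphere in a ring is *standard* if it meets $V$ in two of the evident meridian discs between the slots, and meets the exterior of $V$ in an annulus.

A slope on $\partial P$ is *active* for $P$ if it is a boundary slope of a properly embedded annulus in $P-K$, or twice-punctured disc in $P$, that is not boundary parallel. A piece is *plain* if it has no active slope and every essential Conway sphere in it is boundary parallel. We call $F$ *characteristic* if every piece is plain or a ring, and no slope is active on both sides of its sphere.

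**Theorem 2.3** (Bonahon–Siebenmann [1], [2]).

1. *There is a characteristic family $F$, possibly empty.*
2. *Any essential Conway sphere can be isotoped off any characteristic family.*
3. *In a ring, $\infty$ is the unique active slope on each boundary sphere, and every essential Conway sphere is boundary parallel or isotopic to a standard one.*

We explain how to read this from [1]. The orbifold with cone angle $\pi$ along $K$ is irreducible. So it has a minimal family of incompressible tori and Conway spheres that cuts it into atoroidal and Seifert fibred parts. Each torus cuts off a knot exterior disjoint from $K$, and we keep only the spheres.

The double branched cover of $K$ is a $\mathbb Z/2$-homology sphere, so it contains no Klein bottle and no non-separating closed surface. Hence, in the fibred parts, essential Conway spheres, annuli and twice-punctured discs are vertical. A fibred part that contains an essential Conway sphere has planar base. Since $K$ is connected, only one boundary curve of this base carries mirrors, and a collar of that curve gives the solid torus $V$ (see [12]). Minimality says that adjacent fibrations do not match. Finally, (2) holds for any characteristic family, because a non-empty minimal intersection would make some slope active on both sides.

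## 3. Normal surfaces and parallelity bundles

Fix a diagram of $K$ with $n=c(K)$ crossings. Triangulate $S^2$ with $\lesssim n$ triangles and bounded vertex valence, so that the underlying 4-valent graph is a subcomplex. For example, bisect each edge, triangulate each region by a zigzag, and subdivide barycentrically twice.

View $S^3$ as $S^2\times[0,1]$ with a cone attached to each end. Divide each prism into three tetrahedra, so that a *column* of five tetrahedra lies over each triangle. The resulting triangulation $T$ has $\lesssim n$ tetrahedra, and its edges have bounded valence. We place $K$ in its 1-skeleton, at height $1$ along the overpasses and at height $0$ elsewhere, using vertical edges to pass between the two. Away from the cone points, projection to $S^2$ sends a straight segment in a tetrahedron to a straight segment or a point.

Let $F$ be a characteristic family, isotoped to meet the 1-skeleton in as few points as possible. The usual procedure makes $F$ normal without increasing this number. It never calls for an isotopy across an edge of $K$, because the boundary of a neighbourhood of the disc guiding such an isotopy would contain a compressing disc for $F-K$. We make each normal triangle flat, and each normal square a union of two flat triangles. The normal discs are the 2-cells of a cell structure on $F$, whose vertices include the punctures.

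The normal discs of one type in one tetrahedron form a *stack*. A disc is *covered* on a given side if the stack has another disc on that side. It is *exposed* if it is first or last in its stack. So each tetrahedron has at most $10$ exposed discs.

Fix a piece $P$. Let $U_0$ be the union of the closed normal discs in $\partial P$ that are not covered on the side facing $P$. The product regions between consecutive discs fit together to form the *parallelity bundle*, an $I$-bundle in $P$ with horizontal boundary $\partial P-U_0$. We take its fibres in the faces of $T$ to be straight. Write $x'$ for the other end of the fibre at $x$.

**Lemma 3.1.** *The points $x$ and $x'$ lie in different components of $\partial P-U_0$.*

*Proof.* As in [6], the bundle would otherwise contain a vertical Möbius band. Its boundary would bound a disc in $\partial P$, giving a projective plane in $S^3$. $\square$

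Let $\gamma$ be a simple closed curve in $\partial P-U_0$ that misses the vertices. By Lemma 3.1, the fibres over $\gamma$ form an embedded annulus $A(\gamma)$ with boundary $\gamma\cup\gamma'$. It misses the 1-skeleton of $T$.

**Lemma 3.2.**

1. *If $\gamma$ is not small, then its slope is active for $P$.*
2. *If $\gamma$ is peripheral, then so is $\gamma'$. The once-punctured discs $R$ and $R'$ that they bound are disjoint, and $R\cup A(\gamma)\cup R'$ bounds a ball in $P$ that meets $K$ in one unknotted strand.*

*Proof.* Any annulus in $\partial P$ between $\gamma$ and $\gamma'$ meets $U_0$, by Lemma 3.1. So it contains a component of $U_0$, and hence a vertex. Note also that $\gamma$ and $\gamma'$ have the same linking number with $K$ modulo two.

In (1), $\gamma'$ is therefore not peripheral. Nor does it bound a disc in $F-K$, since $F-K$ is incompressible. If $A(\gamma)$ were parallel to an annulus in $\partial P-K$, isotoping that annulus onto $A(\gamma)$ would reduce the number of vertices. So the slope is active.

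In (2), $\gamma'$ is peripheral, and $R$ and $R'$ are disjoint or nested. Suppose that $R'\subset R$, say. Push $A(\gamma)\cup R'$ slightly into $P$. By Lemma 2.1, $R$ can be isotoped onto this disc through $P$. This removes the vertices of $R-R'$, contradicting minimality. So the discs are disjoint, and Lemma 2.1 provides the ball. $\square$

**Corollary 3.3.** *Every simple closed curve in $F-K$ that misses the exposed discs is small.*

*Proof.* Perturb the curve off the vertices. If it were not small, its slope would be active on both sides, by Lemma 3.2. $\square$

## 4. Diagrams for the pieces

The main geometric step is the following converse to Lemma 2.2.

**Proposition 4.1.** *The pieces of a characteristic family $F$ have diagrams, with $x$ crossings in total, such that*
$$x+\sum_S(1+d(S))\lesssim c(K).$$

*Proof.* Position $F$ as in Section 3. For a piece $P$, let $U(P)$ be the union of the closed normal discs in $\partial P$ that are exposed, or whose neighbour in the stack on the side facing $P$ is exposed. Then $U(P)$ contains $U_0$. The definition treats the two ends of a product region symmetrically, so $\partial P-U(P)$ is invariant under $x\mapsto x'$. Let $N(P)$ be the regular neighbourhood of $U(P)$ in a second derived subdivision of $\partial P$, chosen so that $\partial N(P)$ is also invariant.

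Call a normal disc *shallow* if it meets $U(P)$ for some $P$. A disc in some $U(P)$ is among the first two or the last two of its stack, and edges of $T$ have bounded valence. So each tetrahedron contains a bounded number of shallow discs. If $\ell(S)$ is the number of shallow discs in the sphere $S$, then
$$\sum_S\ell(S)\lesssim n.$$

*Claim 1.* Each sphere $S$ in $\partial P$ contains a component $Z=Z(S,P)$ of $N(P)$ whose complement in $S$ consists of discs, each with at most one puncture.

By Corollary 3.3, each curve of $S\cap\partial N(P)$ bounds a disc with at most one puncture. Any two of these discs are disjoint or nested, since there are four punctures. Remove the outermost ones, and call what remains $Z$. It is either a component of $N(P)$ or the closure of a component of $S-N(P)$. Each removed disc has at most one puncture, so $Z$ contains a curve that splits the punctures into pairs. In the second case this curve misses the exposed discs, contrary to Corollary 3.3. This proves the claim. In particular, $\ell(S)\ge1$.

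Call a puncture of $\partial P$ *deep* if it lies in one of the complementary discs in Claim 1.

*Claim 2.* If a strand of $P$ has one deep end, then both its ends are deep. The two complementary discs containing its ends, together with a vertical annulus, bound a ball in $P$ that meets $K$ in just this strand, which is unknotted. Different strands have disjoint balls.

Let $p$ be a deep end, let $R$ be its complementary disc, and let $\gamma=\partial R$. Lemma 3.2 gives a ball with ends $R$ and $R'$, containing the strand. Let $q\in R'$ be the other end of the strand. As $\gamma'$ lies in $\partial N(P)$, the disc $R'$ lies in an outermost disc $R_1$. So $q$ is deep.

Lemma 3.2 applied to $\partial R_1$ gives a second ball around the same strand. Its other end is a disc that contains $p$ and is bounded by a curve of $\partial N(P)$, so it lies in $R$. If $R'\ne R_1$, the two vertical annuli are disjoint, and $A(\gamma)$ lies inside the second ball. Then $\gamma$ lies in the interior of $R$, which is absurd. Hence $R'=R_1$.

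Balls for different strands have disjoint frontiers, and each contains only one strand. So they are disjoint. This proves the claim.

In each of these balls, isotope the strand to a fibre of the vertical annulus, chosen to be a straight segment in a face of $T$. During this isotopy, each of its ends moves along an arc, its *track*, within its complementary disc. We do this for each piece independently of the others.

All four punctures of each sphere $S$ in $\partial P$ now lie in $Z(S,P)$. Choose a short straight segment in the interior of $Z$. Join the punctures to four points of this segment by disjoint arcs in $Z$, all arriving from the same side. We make these arcs follow a tree in the 1-skeleton of the subdivision of $Z$. They then lie in shallow discs, and meet each in a bounded number of straight segments. Slide the ends of the strands along these arcs, and call the resulting polygonal strands $K_P$.

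*Claim 3.* The strands $K_P$ give diagrams of the pieces with $\lesssim n$ crossings in total.

After the added arcs are pushed slightly into $P$, the ball beyond $S$ meets $K_P$ only in the four points on the short segment. We can therefore shrink it to a tiny ball at that segment, without moving $K_P$. Do this for every sphere in $\partial P$ and project to $S^2$. After a small perturbation, and a bounded number of extra crossings beside each hole, we have a diagram of $P$.

Now count the segments of all the $K_P$ together in one tetrahedron. The added arcs contribute a bounded number. So do the new fibres, since they end on $\partial N(P)$, and each arc of $\partial N(P)$ in a shallow disc carries at most one of them. Every remaining segment is either a whole edge of $K$ or ends at a vertex of a shallow disc. So the total is bounded.

Two segments can cross in the projection only if their columns meet, and then only a bounded number of times. Each column meets a bounded number of others. There are $\lesssim n$ columns and $\lesssim n$ holes, which proves the claim.

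*Claim 4.* For these diagrams, $d(S)\lesssim\ell(S)$ for each sphere $S$.

Let $P$ and $P^*$ be the pieces on the two sides of $S$. Let $Y\subset S$ be the tree formed by the short segment, the four arcs and the tracks for $P$. It joins the four original punctures. Each slope in the frame that comes from $P$ is represented by a curve near $Y$, running a bounded number of times along each branch. Define $Y^*$ in the same way using $P^*$.

The tracks may be exponentially long. However, each joins a boundary point of a disc to its only puncture, so we may replace it by any other such arc without changing the frame. Let $G$ be the graph formed by the two short segments, the eight arcs, $\partial Z(S,P)$ and $\partial Z(S,P^*)$, in general position. It has $\lesssim\ell(S)$ edges.

Choose each track for $P$ to follow a shortest path in the graph dual to $G$, within its own disc. It then crosses each edge of $G$ at most once. Add these tracks to $G$, which still has $\lesssim\ell(S)$ edges, and choose the tracks for $P^*$ in the same way. Then $|Y\cap Y^*|\lesssim\ell(S)$. So the slopes of the two frames have intersection numbers $\lesssim\ell(S)$, and fact (1) of Section 2 proves the claim.

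The proposition follows from Claims 3 and 4. $\square$

## 5. The crossing number of a ring

We now replace the diagram of a ring by a presentation of comparable weight. We use the following known results.

**Theorem 5.1.**

1. (Lackenby [5], [7]) *If $J$ has prime summands $J_i$, then $\sum c(J_i)\le152\,c(J)$. If $L$ is a satellite knot with companion $J$, then $c(J)\le10^{13}c(L)$.*
2. (Lickorish–Thistlethwaite [10]) *Reduced Montesinos diagrams are minimal. In particular, a Montesinos knot $L$ with $k\ge3$ tangles of slopes $s_i\in(0,1)$, and any number of half twists, has $c(L)\ge\sum\|s_i\|$.*
3. (Jackson [3]) *Let $M$ be an orientable Seifert fibre space over an annulus, with singular fibres of types $(\alpha_i,\beta_i)$, where $0<\beta_i<\alpha_i$. If $M$ has a triangulation with $t$ tetrahedra, then $\sum\|\beta_i/\alpha_i\|\lesssim t$.*
4. (Kauffman [4]) *The bracket polynomial of any diagram of a knot $L$ has span at most $4c(L)$.*

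**Proposition 5.2.** *If a knot $L$ has a ring presentation of weight $w$ with no empty slots, then $w\lesssim c(L)$.*

*Proof.* Write $s_i=\beta_i/\alpha_i$, and set
$$N=1+k+\sum\|s_i\|+\sum c(J_i).$$
We first show that $N\lesssim c(L)$. Note that $k\le\sum\|s_i\|$.

*Case 1.* $J$ is trivial.

Then $k\ge3$, and Theorem 5.1(2) applies.

*Case 2.* $J$ is non-trivial.

The winding number of $L$ in $V$ is even. So the double branched cover of $L$ consists of two copies of the exterior of $J$, together with the preimage $M$ of $V$. By [12], $M$ is Seifert fibred over an annulus, with singular fibres of types $(\alpha_i,\beta_i)$. It has incompressible boundary, so $L$ does not lie in a ball in $V$. Thus $L$ is a satellite of $J$, and $\sum c(J_i)\lesssim c(L)$ by Theorem 5.1(1).

By Theorem 5.1(3), it remains to triangulate $M$ with $\lesssim c(L)$ tetrahedra. Build the triangulation of Section 3 from a minimal diagram of $L$, and lift it to the double branched cover. This manifold is irreducible and the two tori $\partial M$ are incompressible, so we can make them normal.

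Let $\mathcal B$ be the part of the parallelity bundle of $M$ lying outside a thin neighbourhood of the non-product regions. Each tetrahedron has at most six non-product regions. So the closure of $M-\mathcal B$ is made of $\lesssim c(L)$ cells of bounded complexity, and the vertical boundary of $\mathcal B$ is divided by fibres into $\lesssim c(L)$ rectangles. The horizontal boundary of $\mathcal B$ lies in two tori and has $\lesssim c(L)$ boundary curves. Hence the base of $\mathcal B$ can be triangulated afresh with $\lesssim c(L)$ triangles, extending the subdivision of its boundary. This divides $\mathcal B$ into prisms. Coning all the cells gives the required triangulation.

In both cases, it remains to bound $e$. For $j\equiv e \pmod 2$, let $L_j$ be the knot obtained by replacing $e$ with $j$, and let $D_j$ be the diagram given by the presentation. The skein relation gives
$$\langle D_j\rangle=aA^{j}+bA^{-3j},$$
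possibly after exchanging $A$ and $A^{-1}$, where $a,b\in\mathbb Q(A)$ do not depend on $j$. Solve for $a$ and $b$ using the two permitted values of $j$ in $\{0,1,2,3\}$. These diagrams have $\lesssim N$ crossings. So $(A^2-A^{-6})a$ and $(A^2-A^{-6})b$ are Laurent polynomials whose exponents have absolute value $\lesssim N$.

Neither $a$ nor $b$ is zero. Otherwise, the modulus of $\langle D_j\rangle$ at $A=e^{i\pi/4}$ would be independent of $j$. This modulus is the determinant of $L_j$. As the winding number is even, the determinant does not depend on $J$, and so it equals
$$\alpha_1\cdots\alpha_k\,\Big|\,j+\sum_i s_i\Big|,$$
which is unbounded in $j$.

It follows that $\langle D_e\rangle$ has span at least $4|e|-C_0N$, for a universal constant $C_0$. By Theorem 5.1(4), $|e|\lesssim c(L)+N\lesssim c(L)$. $\square$

**Corollary 5.3.** *Suppose that a piece of $K$ is a ring, and has a diagram with $x$ crossings and $h$ holes, giving frames $f_1,\dots,f_h$. Then it has a presentation, with weight $w$ and frames $g_1,\dots,g_h$, such that*
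$$w+\sum_j d(f_j,g_j)\lesssim x+h.$$

*Proof.* Let $g_j$ be the nearest frame to $f_j$ that contains the slope $\infty$ of the ring. Choose a presentation with these frames, so that $g_j=\{\infty,0,1\}$ in the coordinates of its slot.

Extend the geodesic from $g_j$ to $f_j$ by three steps, discarding the three slopes of $f_j$ in turn. If $f_j=g_j$, discard $\infty$ first. Each slope $s$ of the resulting frame lies in $(0,1)$, and satisfies $\|s\|>d(f_j,g_j)$ by fact (2) of Section 2.

The rational tangles with these three slopes pair up the punctures in the three possible ways. Fill the hole with the one that pairs them as $K$ does beyond this sphere. Its slope lies in a frame at distance three from $f_j$, so this adds a bounded number of crossings to the diagram.

After all the holes are filled, we have a knot $L$ with $c(L)\lesssim x+h$. It has a presentation of weight at least $w+\sum d(f_j,g_j)$. Now apply Proposition 5.2. $\square$

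## 6. Proof of the main theorems

A *layout* of a prime knot $K$ consists of a characteristic family $F$, a diagram of each plain piece, and a presentation of each of the other pieces, which are rings. It gives two frames on each sphere $S$ of $F$, at some distance $d(S)$. Its *cost* is
$$(\text{total crossings of the diagrams})+(\text{total weight of the presentations})+\sum_S(1+d(S)).$$
Let $m(K)$ be the least cost of a layout.

**Theorem 6.1.** *Every prime knot satisfies $c(K)\lesssim m(K)\lesssim c(K)$.*

*Proof.* The first inequality follows from Lemma 2.2, since a presentation of weight $w$ gives a diagram with $\lesssim w$ crossings. For the second, take the diagrams from Proposition 4.1 and apply Corollary 5.3 to each ring. The total number of holes is twice the number of spheres. So the weights sum to $\lesssim c(K)$, as do the distances through which the frames have moved. The triangle inequality then bounds the new sum $\sum_S d(S)$. $\square$

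**Proposition 6.2.** *Let $K'$ be obtained from a prime knot $K$ by mutation along an essential Conway sphere $S$. Then $K'$ is prime, and $m(K')=m(K)$.*

*Proof.* The two tangles bounded by $S$ are not rational, and they have no local knots by Lemma 2.1. So $K'$ is prime by Lickorish's theorem [9]. Take a layout of $K$ of least cost, and isotope $S$ off its family $F$ using Theorem 2.3. The pieces of $F\cup S$ have incompressible boundary, so all these spheres remain essential for $K'$.

*Case 1.* $S$ is parallel to a sphere of $F$.

The pieces are unchanged. One gluing map is composed with a map that fixes every slope. So we obtain a layout of $K'$ with the same cost.

*Case 2.* $S$ is standard in a ring.

The sphere $S$ divides $J$ into two summands, possibly trivial, and divides the slots into two consecutive runs. The mutation rotates one run, together with the two parallel strands tied in one summand. This may reverse the order of the slots in the run, and the orientation of the summand. It preserves half twists, the linking number of the parallel strands, and every slope on each slot.

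So the result is again a ring. It has the same $k$, $e$ and $s_i$, and its companion has the same prime summands up to reversal. The frames and active slopes on its boundary are unchanged, as are the other pieces. Again we obtain a layout of $K'$ with the same cost.

Thus $m(K')\le m(K)$, and the reverse inequality holds by symmetry. $\square$

*Proof of Theorem 1.2.* Take a layout of least cost. If the given sphere $S$ is parallel to a sphere of its family, apply Lemma 2.2 and Theorem 6.1.

Otherwise, $S$ is standard in a ring. Draw this ring with the two summands of $J$ determined by $S$ tied next to the corresponding runs of slots. This diagram has $\lesssim w$ crossings, where $w$ is the weight of the ring, and $S$ is visible in it. Attaching the other pieces as in Lemma 2.2 alters it only inside its holes. So $S$ is visible in a diagram of $K$ with $\lesssim m(K)\lesssim c(K)$ crossings. $\square$

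*Proof of Theorem 1.1.* Now let $K$ be any knot, and consider a single mutation. Remove all local knots from the two tangles, leaving a knot $K_0$. Then $K$ is the connected sum of $K_0$ and these local knots. Its mutant is the connected sum of the corresponding mutant $K_0'$ and the same local knots, some of which may be reversed.

If either tangle of $K_0$ is rational, then $K_0'=K_0$ as unoriented knots. Otherwise, the sphere is essential for $K_0$, and $K_0$ is prime by [9]. Then $K_0'$ is prime and $m(K_0')=m(K_0)$, by Proposition 6.2.

So the sum of $m$ over the prime summands of a knot is unchanged by mutation. Let $K'$ be obtained from $K$ by any sequence of mutations, and let $K_i$ and $K_i'$ be the prime summands of $K$ and $K'$. Theorems 6.1 and 5.1(1) give
$$c(K')\le\sum_i c(K_i')\lesssim\sum_i m(K_i')=\sum_i m(K_i)\lesssim\sum_i c(K_i)\le152\,c(K).$$
Exchanging the roles of $K$ and $K'$ gives the other inequality. $\square$
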